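\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newtheorem{lab}[prop]{}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\fk}{{\mathfrak{k}}}
\newcommand{\fl}{{\mathfrak{l}}}
\newcommand{\fs}{{\mathfrak{s}}}
\newcommand{\scrO}{{\mathscr{O}}}
\newcommand{\scrU}{{\mathscr{U}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\subset}{\subseteq}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\bil}[2]{\langle{#1},{#2}\rangle}

\begin{document}

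\title{Finiteness of spectrahedral orbitopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact connected Lie group. By a theorem of Kobert and
Scheiderer, orbits in polar representations of $K$ have spectrahedral
convex hulls. We prove a finiteness theorem in the opposite direction,
valid for all orbits. If $V$ is an irreducible representation whose
dimension exceeds a constant depending only on $K$, then no nonzero
orbit in $V$ has a convex hull that is a spectrahedron, or even rigidly
convex. So a semisimple group has spectrahedral orbitopes of positive
dimension in only finitely many irreducible representations. The bound
extends to representations with a bounded number of inequivalent
summands. We also show that a semisimple group has only finitely many
representations, irreducible or not, that contain a full-dimensional
biorbitope. Both results follow from a theorem on faces: in a large
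irreducible representation, every nonzero orbit has a nonempty open set
of $k$-tuples that span simplicial faces of its convex hull. The proof
uses Gabber's theorem on the involutivity of characteristic varieties.
\end{abstract}

\maketitle


\section*{Introduction}

Given a real representation $V$ of a compact Lie group $K$ and a vector
$x\in V$, write $\scrO_x$ for the convex hull of the orbit $Kx$. The
systematic study of these \emph{orbitopes} began with Sanyal, Sottile
and Sturmfels \cite{sss}. One of their ten guiding questions asks which
$SO(n)$-orbitopes are spectrahedra, that is, solution sets of linear
matrix inequalities \cite[Question~8]{sss}. The broadest positive answer
is due to Kobert and Scheiderer \cite{ks}, who built on examples from
\cite{sss} and \cite{spw}. They proved that $\scrO_x$ is a spectrahedron
whenever $K$ is connected and $V$ is polar. They also proved that the
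polar body $\scrO_x^o$ is then the convex hull of finitely many orbits,
and they determined when a single orbit suffices. Related results on
invariant convex sets in polar representations are in \cite{ss} and
\cite{bkm}.

Polar representations are rare, and the present paper asks how far these
phenomena can reach outside of them. Negative results are known for
particular families. Among them are the Barvinok--Novik orbitopes
\cite{si}, the Grassmann orbitope $G_{3,6}$ \cite[Theorem~7.6]{sss},
most Veronese orbitopes \cite{sch}, and many orbitopes of the $2$-torus
\cite[4.1]{ks}. In each of them the orbit is given explicitly. The
difficulty of the general problem is that $\scrO_x$ depends on $x$ in an
essential way. A large representation has many parameters of orbits, and
any special value could conceivably give a spectrahedron. We know of no
earlier result that excludes this for all orbits in all large
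irreducible representations, even for $K=SO(3)$.

We prove the following. Let $K$ be any compact connected Lie group. There
is a constant $N$ such that no nonzero orbitope in an irreducible
representation of dimension larger than $N$ is a spectrahedron (Theorem
\ref{main}). The same holds for full-dimensional orbitopes in
representations with at most $m$ inequivalent irreducible summands, with
$N$ depending on $m$ as well. Hence for semisimple $K$, spectrahedral
orbitopes occur in only finitely many irreducible representations
(Corollary \ref{finite}). For each $n\ge3$, this reduces the irreducible
case of the question from \cite{sss} to finitely many representations.
The constant can also be chosen to depend on the dimension of the orbit
instead of the group (Corollary \ref{orbitdim}). All of this holds for
rigidly convex sets as well, a class now known to be strictly larger than
that of spectrahedra \cite{oai}. The second phenomenon of \cite{ks} is
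finite without any restriction on the summands: a semisimple group has
only finitely many representations with a full-dimensional orbitope whose
polar is the convex hull of finitely many orbits (Corollary \ref{biorb}).

These results come from a statement about faces. For every $k$, and for
every nonzero orbit in a sufficiently large irreducible representation,
there is a nonempty open set of $k$-tuples of orbit points that span
exposed simplicial faces (Theorem \ref{faces}). For the symmetric moment
curve, local neighborliness of this kind is known from \cite{bln}. If the
orbitope is a spectrahedron, the existence of such faces forces
\emph{every} $k$-tuple into the boundary. This is impossible, because
matrix coefficients are eigenfunctions of the Laplacian. The idea of
following a secant variety from the boundary of an orbitope into its
interior is taken from Sinn \cite{si}.

The main work lies in Theorem \ref{faces}. We add contact points one at a
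time, and have to show that the new point is not confined to a proper
submanifold of the orbit. This is a problem on projections from tangent
spaces, similar in spirit to the tangential trisecant lemma for curves
\cite{ka}. We solve it in Theorem \ref{tangency}. The essential tool is
Gabber's involutivity theorem \cite{ga}, which we use to produce a Lie
subalgebra in the way Fernando does in \cite{fe}. It enters through a
compactness argument, so our constants are not effective. For
spectrahedra, the case of an unbounded number of summands remains open
(Remark \ref{open}).

Section~1 fixes notation. Section~2 contains an estimate for
factorizations of compact Lie algebras. Gabber's theorem and its
consequence for orbits are stated in Section~3, and the tangency theorem
is proved in Section~4. Simplicial faces are constructed in Section~5.
The finiteness theorems for spectrahedra and for coorbitopes follow in
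Sections 6 and~7. Section~8 discusses examples and the limits of the
results.


\section{Orbitopes and algebraic interiors}

\begin{lab}\label{setup}
Throughout, $K$ is a compact connected Lie group with Lie algebra $\fk$,
and $a=\dim\fk$. Representations are real, finite-dimensional and
orthogonal. For $x\in V$ we put $M=Kx$, $d=\dim M$ and
$\scrO_x=\conv(M)$. The orbit $M$ is a compact connected real analytic
manifold and a semialgebraic set. Its tangent space $T_pM=\fk p$ is
orthogonal to $p$. We use generic smoothness of semialgebraic maps,
semialgebraic selections and dimension counts without further comment,
see \cite{bcr}.

If $\scrO_x$ is full-dimensional, then $V$ has no nonzero fixed vector.
So linear functions have mean zero on $M$, and $0$ is an interior point
of $\scrO_x$. Moreover $x$ has a nonzero component in each irreducible
summand. If $V$ is irreducible and nontrivial, then $\scrO_x$ is
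full-dimensional for all $x\ne0$.

For a Lie algebra $\fs$, let $U_r(\fs)$ be the space of elements of
degree $\le r$ in the enveloping algebra $U(\fs)$. For a linear subspace
$W\subset V$ we write
$$W_r\>=\>U_r(\fk)\,W.$$
Note that $\dim W_r\le(a+1)^r\dim W$.
\end{lab}

\begin{lab}\label{algint}
Following Helton and Vinnikov \cite{hv}, we call a full-dimensional
compact convex set an \emph{algebraic interior} if some polynomial
vanishes on its boundary and has no zero in its interior. Rigidly convex
bodies have this property by definition. So has every full-dimensional
compact spectrahedron. Indeed, after the common kernel is removed, a
defining matrix pencil is positive definite exactly at the interior
points, and one takes its determinant.
\end{lab}

\begin{lab}
Let $V$ be irreducible of dimension $n$. A symmetric operator commuting
with $K$ is scalar. Applied to the average of the operators
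$v\mapsto\bil v{gy}gy$, this gives
\begin{equation}\label{schur}
\int_K\bil v{gy}^2\,dg\>=\>\frac{|v|^2|y|^2}n\qquad(v,y\in V).
\end{equation}
\end{lab}

\begin{lem}\label{generic}
Let $V$ be irreducible, and let $W\subset V$ be a subspace with
$(d+1)\dim W<\dim V$. Then $(\R p+T_pM)\cap W=0$ for all $p$ in an open
dense subset of $M$.
\end{lem}

\begin{proof}
Choose orthonormal bases $(v_i)$ of $W$ and $(y_j)$ of $E=\R x+T_xM$. By
\eqref{schur}, the function $\sum_{i,j}\bil{v_i}{gy_j}^2$ on $K$ has mean
less than $1$. Its value is at least $1$ whenever $gE\cap W\ne0$. So the
closed analytic subset of $K$ defined by $gE\cap W\ne0$ is proper, and
therefore nowhere dense.
\end{proof}


\section{Background on compact Lie algebras}

\begin{lab}\label{casimir}
A prime denotes the derived algebra. We equip $\fk'$ with the negative of
its Killing form. For a subalgebra $\fs\subset\fk'$ with orthonormal
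basis $(s_b)$, let $\Delta_\fs=-\sum_bs_b^2$. On any representation $V$
this operator is positive semidefinite and commutes with $\fs$.

If $V$ is irreducible, $\Delta_{\fk'}$ acts by a scalar $\lambda(V)$. The
complexification of $V$ has at most two irreducible summands, and these
stay irreducible under $\fk'$. Since $\fk'$ has only finitely many
irreducible representations with bounded Casimir eigenvalue, $\lambda(V)$
tends to infinity with $\dim V$.

When $\fs$ is given, $V[t]$ denotes the sum of the eigenspaces of
$\Delta_\fs$ with eigenvalue $\le t^2$. We have
\begin{equation}\label{shift}
\fk'\,V[t]\subset V[t+1],\qquad\fk'\,V[t+1]^\bot\subset V[t]^\bot.
\end{equation}
To see this, note that $\Delta_\fs\le\Delta_{\fk'}=1$ on $\fk'$. By the
triangle inequality, $(\sum_b|s_bz|^2)^{1/2}\le(t+1)|z|$ for all
$z\in\fk'\otimes V[t]$. The action map $\fk'\otimes V[t]\to V$ is
$\fs$-equivariant, which gives the first inclusion. The second follows by
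taking adjoints.
\end{lab}

The next lemma is due to Onishchik, see \cite{on}. We include the short
proof.

\begin{lem}\label{onish}
If $\fs,\fl$ are subalgebras with $\fk=\fs+\fl$, then $\fk'=\fs'+\fl'$.
\end{lem}

\begin{proof}
Projection along the center does not change $\fs'$ or $\fl'$, so we can
assume that $K$ is semisimple. Let $S$, $L$ be the closures of the
analytic subgroups belonging to $\fs$, $\fl$. Their Lie algebras still
have derived algebras $\fs'$, $\fl'$. The $S$-orbit of the base point in
$K/L$ is open and closed, so $S/(S\cap L)=K/L$. This space has finite
fundamental group, and so has its finite covering $S/(S\cap L)_0$. The
latter fibers with connected fibers over the torus $S/S'(S\cap L)_0$,
where $S'$ is the commutator group. So this torus is trivial, and $S'$ is
transitive on $K/L$. Thus $\fk=\fs'+\mathrm{Lie}(L)$. Now repeat the
argument for the pair $(L,S')$.
\end{proof}

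\begin{lab}\label{factor}
A \emph{factorization} is a pair $(\fs,\fl)$ of semisimple subalgebras
(zero is allowed) with $\fk'=\fs+\fl$. The product of the corresponding
compact subgroups is then the whole commutator group of $K$. So any
conjugates of $\fs$ and $\fl$ form a factorization again. There are only
finitely many conjugacy classes of semisimple subalgebras in $\fk'$
\cite{ri}, and hence the set of factorizations is compact. Consequently
there is a constant $c$, depending only on $K$, with the following
property. For every factorization, every $e\in\fk'$ can be written as
$e=s+l$ with $s\in\fs$, $l\in\fl$ and $|s|\le c|e|$.
\end{lab}

\begin{prop}\label{elliptic}
For every $b$ there is a constant $N$ with the following property. Let
$V$ be irreducible with $\dim V>N$, let $(\fs,\fl)$ be a factorization,
and let $B\subset V$ be an $\fs$-invariant subspace with
$0<\dim B\le b$. If $p\in V$ satisfies $\fl p\subset B$, then
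$p\in B+\fk'B$.
\end{prop}

\begin{proof}
Write $\lambda=\lambda(V)$. There are finitely many conjugacy classes of
$\fs$, and each has finitely many representations of dimension $\le b$.
So $B\subset V[t]$ for a number $t$ that depends only on $K$ and $b$. Let
$(e_i)$ be an orthonormal basis of $\fk'$ and $(s_j)$ one of $\fs$.

We first show that $\fl$ annihilates no nonzero vector when $\lambda$ is
large. Suppose $\fl y=0$ and $y\ne0$. For $g\in K$ write $e_i=s+l$ with
$s\in\fs$, $|s|\le c$ and $l\in\Ad(g)\fl$. Since $lgy=0$, every $v\in V$
satisfies
$$\bil{e_iv}{gy}^2\>=\>\bil{sv}{gy}^2\>\le\>c^2\sum_j\bil{s_jv}{gy}^2.$$
Summing over $i$ and integrating over $K$, we get
$\lambda|v|^2\le ac^2\bil{\Delta_\fs v}v$ from \eqref{schur}. For
$0\ne v\in B$ this gives $\lambda\le ac^2t^2$, which is false for large
$N$.

The space $B_1=B+\fk'B$ is $\fs$-invariant, and $B_1\subset V[t+1]$ by
\eqref{shift}. Use \ref{factor} to write $e_i=\sigma_i+l_i$ and
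$[e_i,\sigma_i]=\tilde\sigma_i+\tilde l_i$, with
$\sigma_i,\tilde\sigma_i\in\fs$ of bounded norm and
$l_i,\tilde l_i\in\fl$. Then
$$e_i^2p-(\sigma_i^2+\tilde\sigma_i)p\>=\>
e_il_ip+\sigma_il_ip+\tilde l_ip\>\in\>B_1.$$
So the element $E=-\sum_i(\sigma_i^2+\tilde\sigma_i)$ of $U(\fs)$
satisfies $(\lambda-E)p\in B_1$.

The operator $E$ preserves every eigenspace of $\Delta_\fs$. On the
eigenspace with eigenvalue $\tau^2$ its norm is at most $c_1(1+\tau^2)$,
where $c_1$ depends only on $K$. For large $N$, therefore, $\lambda-E$ is
invertible on $V[t+3]$, and its kernel in $V$ lies in $V[t+3]^\bot$. In
particular $\lambda-E$ maps $B_1$ onto itself. So $p=p_1+p_2$ with
$p_1\in B_1$ and $(\lambda-E)p_2=0$. By \eqref{shift} we have
$\fl p_2\subset V[t+2]^\bot$. On the other hand,
$\fl p_2\subset\fl p+\fl p_1\subset V[t+2]$. Hence $\fl p_2=0$, and
$p_2=0$ by the first step.
\end{proof}


\section{Gabber's involutivity theorem}

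\begin{lab}
Let $\fs$ be a finite-dimensional Lie algebra over a field of
characteristic zero, and let $u$ be an element of an $\fs$-module. The
associated graded ring of $U(\fs)$ is $\Sym(\fs)$. It carries a Poisson
bracket that extends the Lie bracket of $\fs$. Let
$I(u)\subset\Sym(\fs)$ be the ideal generated by the leading terms of all
elements of $U(\fs)$ that annihilate $u$. Then $\Sym(\fs)/I(u)$ is the
graded module associated with the filtration $(U_r(\fs)u)_r$ of
$U(\fs)u$.

Gabber's theorem \cite[Theorem~I]{ga} concerns a finitely generated
module over a filtered ring whose graded ring is a commutative noetherian
$\Q$-algebra. It says that the radical of the annihilator of the graded
module, for a good filtration, is closed under the Poisson bracket. We
need the following special case.
\end{lab}

\begin{thm}[Gabber]\label{gabber}
The ideal $\sqrt{I(u)}$ is closed under the Poisson bracket. In
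particular, $\fs\cap\sqrt{I(u)}$ is a Lie subalgebra of $\fs$.
\end{thm}

The next statement is a uniform variant of an argument from \cite{fe}.

\begin{prop}\label{uniform}
Given $a$ and $w$, there is an integer $C$ with the following property.
Let $\fs$ be a real Lie algebra of dimension $\le a$, and let $u$ be an
element of an $\fs$-module. Assume that $\fs$ is generated, as a Lie
algebra, by elements $\xi$ that satisfy
\begin{equation}\label{integral}
\xi^mu\in U_{m-1}(\fs)u\quad\text{for some }m\text{ with }1\le m\le w.
\end{equation}
Then $\dim U(\fs)u\le C$.
\end{prop}

\begin{proof}
Otherwise there are examples $(\fs_\nu,u_\nu)$ with
$\dim U(\fs_\nu)u_\nu\ge\nu$. For each $\nu$ choose $a$ generators
satisfying \eqref{integral}, with repetitions allowed. Their iterated
brackets of length $\le a$ span $\fs_\nu$. Take ultraproducts with
respect to a nonprincipal ultrafilter. We obtain a Lie algebra $\fs$ of
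dimension $\le a$ over an ultrapower of $\R$, an element $u$ of an
$\fs$-module, and $a$ elements that generate $\fs$.

For fixed $r$, the space $U_r(\fs)u$ is spanned by the finitely many
monomials of degree $\le r$ in a basis, applied to $u$. So it is the
ultraproduct of the spaces $U_r(\fs_\nu)u_\nu$. Hence the generators of
$\fs$ satisfy \eqref{integral}, and so they lie in $\sqrt{I(u)}$. By
Theorem \ref{gabber} we get $\fs\subset\sqrt{I(u)}$. Thus
$\Sym(\fs)/I(u)$ is finite-dimensional, and $U_{r+1}(\fs)u=U_r(\fs)u$ for
some $r$. The same equality holds for infinitely many $\nu$. For these,
$U(\fs_\nu)u_\nu=U_r(\fs_\nu)u_\nu$ has dimension at most $(a+1)^r$, a
contradiction.
\end{proof}

\begin{cor}\label{subgroup}
Let $g\colon D\to K$ be a smooth map from a manifold $D$, and let
$\fs\subset\fk$ be the subalgebra generated by the values of the form
$g^{-1}dg$. Let $V$ be a representation of $K$ and $u\in V$. If the
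vectors $g(p)u$ $(p\in D)$ lie in a subspace of dimension $\le w$, then
$\dim U(\fs)u\le C$, where $C$ depends only on $a$ and $w$.
\end{cor}

\begin{proof}
Assume $u\ne0$. Let $p(t)$ be a smooth curve in $D$, and put
$h(t)=g(p(0))^{-1}g(p(t))$. Then $h'(t)=h(t)\xi(t)$ with $\xi(t)\in\fs$.
Repeated differentiation gives
$$h^{(m)}(0)u\>\in\>\xi(0)^mu+U_{m-1}(\fs)u\qquad(m\ge1).$$
The $w+1$ vectors $h^{(m)}(0)u$, $0\le m\le w$, are linearly dependent.
So $\xi(0)$ satisfies \eqref{integral}. The elements $\xi(0)$ obtained in
this way generate $\fs$, and Proposition \ref{uniform} applies.
\end{proof}


\section{A tangency theorem for orbits}

Project an orbit $M$ from a subspace $W$, and pass to projective space.
The following theorem deals with proper submanifolds $D\subset M$ along
which the differential of this map has the same image on $TM$ as on $TD$.
In a large irreducible representation, such a submanifold has to stay
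within a bounded number of derivatives of $W$.

\begin{thm}\label{tangency}
For every $w$ there are integers $R\ge1$ and $N$, depending only on $K$
and $w$, with the following property. Let $V$ be irreducible with
$\dim V>N$, let $M\subset V$ be an orbit, and let $W\subset V$ be a
subspace with $\dim W\le w$. If $D\subset M$ is a smooth submanifold with
$\dim D<\dim M$, and if
\begin{equation}\label{tang}
T_pM\>\subset\>W+\R p+T_pD\qquad\text{for all }p\in D,
\end{equation}
then $D\subset W_R$.
\end{thm}

\begin{proof}
Let $C$ be the constant of Corollary \ref{subgroup} for subspaces of
dimension $\le(a+1)^aw$. Put $R=a+C+1$, and let $N$ be the constant of
Proposition \ref{elliptic} for $b=aC$. Suppose that $D\not\subset W_R$.
Replacing $D$ by an open subset, we can assume $D\cap W_R=\varnothing$.

For $0\le r\le a+1$, the dimension of $\{\xi\in\fk\colon\xi p\in
W_r+\R p\}$ is upper semicontinuous in $p\in D$. After shrinking $D$
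again, these dimensions are constant, $D$ is connected, and there are a
point $p_0\in D$ and a smooth map $g\colon D\to K$ with $g(p_0)=1$ and
$g(p)p_0=p$. The spaces
$$\fl_r(p)\>=\>\{\xi\in\fk\colon g(p)\,\xi p_0\in W_r+\R p\}$$
form an ascending chain of smooth subbundles of $D\times\fk$. So there is
$r\le a$ with $\fl_r(p)=\fl_{r+1}(p)$ for all $p\in D$. We fix this $r$.

\smallskip
\emph{Step 1: The space $\fl_r(p)$ is a constant subalgebra.}
Let $p(t)$ be a curve in $D$, write $g(t)=g(p(t))$, and let
$\xi(t)\in\fl_r(p(t))$ be a smooth section. There is a unique smooth real
function $\chi(t)$ with
$$g(t)\bigl(\xi(t)-\chi(t)\bigr)p_0\>\in\>W_r.$$
We differentiate. Since $g'(t)g(t)^{-1}\in\fk$ maps $W_r$ into $W_{r+1}$,
we get
\begin{equation}\label{deriv}
g(t)\bigl(\xi'(t)-\chi'(t)\bigr)p_0\>\in\>W_{r+1}.
\end{equation}
So $\xi'(t)\in\fl_{r+1}(p(t))=\fl_r(p(t))$. As this holds for all
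sections, $\fl:=\fl_r(p)$ is independent of $p$. Taking $\xi(t)$
constant in \eqref{deriv} gives $\chi'=0$, because $p(t)\notin W_{r+1}$.
Hence there is a linear form $\chi$ on $\fl$ such that the vectors
$u_\xi=\xi p_0-\chi(\xi)p_0$ satisfy
\begin{equation}\label{rigid}
g(p)\,u_\xi\in W_r\qquad(\xi\in\fl,\ p\in D).
\end{equation}
For $\xi,\eta\in\fl$ we have
$$[\xi,\eta]p_0\>=\>\chi(\eta)u_\xi-\chi(\xi)u_\eta+\xi u_\eta-\eta u_\xi
\>\in\>W_{r+1}.$$
Therefore $[\xi,\eta]\in\fl_{r+1}(p_0)=\fl$ and $\chi([\xi,\eta])=0$. So
$\fl$ is a subalgebra, and $\fl'p_0$ is contained in
$B_0=\{u_\xi\colon\xi\in\fl\}$.

\smallskip
\emph{Step 2: A complementary subalgebra.}
Let $\fs\subset\fk$ be generated by the values of $g^{-1}dg$. Then
$T_{p_0}D\subset\fs p_0$. By \eqref{tang}, for every $\xi\in\fk$ there is
$\eta\in\fs$ with $(\xi-\eta)p_0\in W+\R p_0$. Thus $\fk=\fs+\fl$, and
$(\fs',\fl')$ is a factorization by Lemma \ref{onish}.

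Since $T_{p_0}D\ne T_{p_0}M$, condition \eqref{tang} also gives
$\xi\in\fk$ with $0\ne\xi p_0\in W+\R p_0$. Then $\xi\in\fl$, and
$u_\xi\ne0$ because $\xi p_0$ is orthogonal to $p_0$. So $B_0\ne0$.

\smallskip
\emph{Step 3: Conclusion.}
By \eqref{rigid} and Corollary \ref{subgroup}, we have
$\dim U(\fs)u\le C$ for all $u\in B_0$. In particular
$U(\fs)u=U_C(\fs)u$. So $B=U(\fs)B_0$ is a nonzero $\fs'$-invariant
subspace of $W_{r+C}$ of dimension $\le aC$. It contains $\fl'p_0$. By
Proposition \ref{elliptic},
$$p_0\>\in\>B+\fk'B\>\subset\>W_{r+C+1}\>\subset\>W_R.$$
This contradicts $D\cap W_R=\varnothing$.
\end{proof}


\section{Simplicial faces}

\begin{dfn}
Let $S=(p_1,\dots,p_k)\in M^k$. We also write $S$ for the set of these
points. Let $A(S)$ be the space of affine functions $f$ on $V$ for which
$f|_M$ and its differential vanish at every $p_i$. The tuple $S$ is
\emph{regular} if
\begin{itemize}
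\item[(a)] $A(S)$ has codimension $k(d+1)$ in the space of all affine
functions, and
\item[(b)] some $f\in A(S)$ is positive on $M\setminus S$, and the
Hessian of $f|_M$ is positive definite at every $p_i$.
\end{itemize}
\end{dfn}

The points of a regular tuple are affinely independent by (a). By (b)
they are the vertices of an exposed face of $\scrO_x$. Regularity is an
open condition. Indeed, (a) is open, and where it holds the space $A(S)$
varies continuously. A small perturbation of $f$ that lies in $A(S')$,
for $S'$ near $S$, has nondegenerate local minima with value $0$ at the
points of $S'$ and is positive elsewhere on $M$.

\begin{thm}\label{faces}
For every $k$ there is a constant $N(k)$, depending only on $K$ and $k$,
with the following property. If $V$ is irreducible with $\dim V>N(k)$,
and if $0\ne x\in V$, then the regular $k$-tuples form a nonempty open
subset of $(Kx)^k$. Each of them is the vertex set of an exposed
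$(k-1)$-dimensional simplex face of $\scrO_x$.
\end{thm}

The proof is by induction on the length of the tuple. We first set up
the induction step and prove two lemmas.

\begin{lab}\label{step}
Put $w=k(a+1)$, and let $R$ and $N$ be as in Theorem \ref{tangency}. Let
$N(k)=\max\{N,(a+1)^{R+1}w\}$, and assume $\dim V>N(k)$. Let
$S=(p_1,\dots,p_j)$ be a regular tuple with $1\le j<k$. Write $A=A(S)$,
and fix $f_0\in A$ as in (b). Let
$$W\>=\>\sum_{i=1}^j(\R p_i+T_{p_i}M).$$
Then $\dim W\le w$ and $W_R\ne V$, and every linear function that
vanishes on $W$ belongs to $A$. By Lemma \ref{generic}, the set
$$M^\circ\>=\>\{p\in M\colon(\R p+T_pM)\cap W_1=0\}$$
is open and dense in $M$.

For $\varphi\in A$, the quotient $\varphi/f_0$ is bounded on
$M\setminus S$, since the zeros of $f_0$ are nondegenerate. Let
$\Vert\varphi\Vert$ be its supremum norm, and put
$$h(\varphi)=\sup_{M\setminus S}\frac\varphi{f_0},\qquad
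f_\varphi=h(\varphi)f_0-\varphi,\qquad
Z(\varphi)=\{p\in M\setminus S\colon f_\varphi(p)=0\}.$$
So $f_\varphi\in A$ is nonnegative on $M$.

Choose a nonzero linear function $\varphi_0$ that vanishes on $W_R$. It
has mean zero on $M$ and is not identically zero there, so
$h_0:=h(\varphi_0)>0$. Since $\fk\fk p_i\subset W_1$, the function
$\varphi_0|_M$ vanishes to order at least three at every $p_i$. So the
set
$$Y\>=\>\{p\in M\colon\varphi_0(p)\le\tfrac14h_0f_0(p)\}$$
contains a neighborhood of $S$. It also contains $M\cap W_R$. If
$\Vert\varphi-\varphi_0\Vert<h_0/4$, then $h(\varphi)>3h_0/4$, and hence
$f_\varphi\ge h_0f_0/4$ on $Y$. For such $\varphi$ we conclude:
\begin{itemize}
\item[(i)] $Z(\varphi)$ is nonempty and disjoint from $W_R$;
\item[(ii)] the Hessian of $f_\varphi|_M$ is positive definite at every
$p_i$.
\end{itemize}
The function $h$ is semialgebraic. So there is an open ball
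$\scrU\subset A$ on which (i) and (ii) hold and $h$ is smooth. Let
$\varphi\in\scrU$ and $p\in Z(\varphi)$. The inequality
$h(\psi)\ge\psi(p)/f_0(p)$ holds for all $\psi\in A$, with equality at
$\psi=\varphi$. Therefore
\begin{equation}\label{grad}
dh_\varphi(\psi)\>=\>\frac{\psi(p)}{f_0(p)}\qquad(\psi\in A).
\end{equation}
\end{lab}

\begin{lem}\label{submersion}
Let $\scrU'\subset\scrU$ be an open ball, and let $p\colon\scrU'\to M$ be
a semialgebraic map with $p(\varphi)\in Z(\varphi)$ for all $\varphi$. On
a dense open subset of $\scrU'$, the map $p$ is a smooth submersion with
values in $M^\circ$, and the Hessian of $f_\varphi|_M$ at $p(\varphi)$ is
positive definite.
\end{lem}

\begin{proof}
On a dense open set, $p$ is smooth of locally constant rank. Near a point
of this set, its image is a submanifold $D\subset M$ whose tangent spaces
are the images of $dp$. Fix $\varphi$ in such a neighborhood, write
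$p=p(\varphi)$, and let $H$ be the Hessian of $f_\varphi|_M$ at $p$. It
is positive semidefinite.

The differential of $f_\varphi|_M$ vanishes at $p(\varphi)$, identically
in $\varphi$. We differentiate this identity in the direction
$\psi=\bil v\cdot$, where $v$ is orthogonal to $W+\R p$. By \eqref{grad}
we have $dh_\varphi(\psi)=0$, so the derivative of $f_\varphi$ in this
direction is $-\psi$. We obtain
\begin{equation}\label{hess}
H\bigl(dp(\psi),X\bigr)\>=\>\bil vX\qquad(X\in T_pM).
\end{equation}
Assume that $v$ is also orthogonal to $T_pD$. Taking $X=dp(\psi)\in T_pD$
gives $H(X,X)=0$. Since $H$ is semidefinite, $H(X,\cdot)=0$. So $v$ is
orthogonal to $T_pM$ by \eqref{hess}. This proves that $D$ satisfies
\eqref{tang}.

By (i), $D$ is disjoint from $W_R$. So $\dim D=\dim M$ by Theorem
\ref{tangency}, and $p$ is a submersion. It follows that
$p(\varphi)\in M^\circ$ on a dense open set. For $p\in M^\circ$, every
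linear form on $T_pM$ is of the form $\bil v\cdot$ with $v$ orthogonal to
$W+\R p$. So $H$ is nondegenerate by \eqref{hess}.
\end{proof}

\begin{lem}\label{unique}
The set of $\varphi\in\scrU$ for which $Z(\varphi)$ has more than one
element is nowhere dense.
\end{lem}

\begin{proof}
The set is semialgebraic, so otherwise it contains a ball. On this ball
choose semialgebraic maps $p,q$ such that $p(\varphi)\ne q(\varphi)$ both
lie in $Z(\varphi)$. By Lemma \ref{submersion} we can shrink the ball so
that both maps are smooth submersions into $M^\circ$. Apply \eqref{grad}
to the linear functions that vanish on $W$. This gives
$$q\>=\>\alpha p+z,\qquad\alpha=f_0(q)/f_0(p)>0,\quad z\in W,$$
where $\alpha$ and $z$ are smooth functions of $\varphi$. Fix $\varphi$
and $\xi\in\fk$, and choose $\psi\in A$ with $dp(\psi)=\xi p$. Then
$$dq(\psi)-\xi q\>=\>d\alpha(\psi)\,p+dz(\psi)-\xi z.$$
The left side lies in $T_qM$, and the right side lies in
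$\R p+W_1=\R q+W_1$. These two spaces meet only in $0$, since
$q\in M^\circ$. So both sides vanish. As $p\notin W_1$, we get
$d\alpha(\psi)=0$ and $\xi z=dz(\psi)$.

Hence the linear span of all values of $z$ is $\fk$-invariant. It is
contained in $W\ne V$, so it is zero. Thus $q=\alpha p$ with $\alpha>0$.
Since $|q|=|p|$ we get $q=p$, a contradiction.
\end{proof}

\begin{lab}
\textsc{Proof} of Theorem \ref{faces}.
It suffices to find one regular $k$-tuple. Any single point $p\in M$ is
regular, as the function $|p|^2-\bil p\cdot$ shows. Let $S$ be a regular
$j$-tuple with $j<k$, and use the notation of \ref{step}. By Lemmas
\ref{submersion} and \ref{unique}, there is $\varphi\in\scrU$ such that
$Z(\varphi)$ consists of a single point $p\in M^\circ$, and such that the
Hessian of $f_\varphi|_M$ at $p$ is positive definite. Together with
(ii), this shows that $(S,p)$ satisfies (b). Since $p\in M^\circ$, the
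linear functions vanishing on $W$ attain every value and every
differential along $M$ at $p$. So $(S,p)$ satisfies (a) as well.
\qed
\end{lab}

We say that a tuple in $M^k$ is \emph{supported} if some nonzero affine
function is nonnegative on $M$ and vanishes at all points of the tuple.

\begin{cor}\label{supported}
Let $V$ be any representation, and let $\scrO_x\subset V$ be
full-dimensional. If $V$ has an irreducible summand of dimension $>N(k)$,
then the set of supported $k$-tuples has nonempty interior in $M^k$.
\end{cor}

\begin{proof}
The projection onto the summand maps $M$ onto a nonzero orbit. Every
tuple that projects to a regular tuple is supported.
\end{proof}


\section{Spectrahedral orbitopes}

\begin{thm}\label{main}
Let $K$ be a compact connected Lie group and $m\ge1$. There is a constant
$N$, depending only on $K$ and $m$, with the following property. Let $V$
be a representation of $K$ with at most $m$ inequivalent irreducible
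summands. If some full-dimensional orbitope in $V$ is an algebraic
interior, then $\dim V\le N$. This applies in particular if the orbitope
is a spectrahedron or is rigidly convex.
\end{thm}

The proof plays Corollary \ref{supported} against the following lemma.

\begin{lem}\label{laplace}
Let $V$ have at most $m$ inequivalent irreducible summands, and let
$\scrO_x\subset V$ be full-dimensional. For $k\ge(2m+1)^d$, some
$k$-tuple in $M$ is not supported.
\end{lem}

\begin{proof}
Assume that all $k$-tuples are supported. Choose a smooth chart
$y\colon\R^d\to M$ with $y(0)=x$. For $\epsilon>0$ there is an affine
function $f_\epsilon$ of norm one, nonnegative on $M$, such that
$f_\epsilon\circ y$ vanishes on the grid $\epsilon\{0,1,\dots,2m\}^d$.
Along a sequence $\epsilon\to0$, the functions $f_\epsilon$ converge to
some $f\ne0$. The divided differences of $f_\epsilon\circ y$ on the grid
are zero. In the limit we see that all derivatives of $f|_M$ of order
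$\le2m$ vanish at $x$. Write $f=\gamma+\bil v\cdot$ with $\gamma\in\R$.

Let $(e_i)$ be an orthonormal basis of $\fk$ for an invariant inner
product, and let $\Omega=-\sum_ie_i^2$. As $V$ has no nonzero fixed
vector, $\Omega$ is positive definite on $V$. It has at most $m$
different eigenvalues. Hence $x$ is a linear combination of
$\Omega x,\dots,\Omega^mx$. For $1\le j\le m$, the number
$\bil v{\Omega^jx}$ is a sum of derivatives of order $2j$ of
$g\mapsto f(gx)$ at the identity, so it is zero. Therefore $\bil vx=0$,
and $\gamma=f(x)=0$. Now $f$ is linear and nonnegative on $M$. Its mean
is zero, so it vanishes on $M$. This contradicts $f\ne0$.
\end{proof}

\begin{lab}
\textsc{Proof} of Theorem \ref{main}.
Let $k=(2m+1)^a$. Let $\scrO_x$ be full-dimensional, and let $q$ be a
polynomial that vanishes on its boundary and nowhere in its interior. A
tuple is supported if and only if its barycenter lies on the boundary of
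$\scrO_x$. So the supported tuples are exactly the zeros of the real
analytic function
$$M^k\to\R,\qquad(p_1,\dots,p_k)\mapsto
q\Bigl(\frac{p_1+\dots+p_k}k\Bigr).$$
By Lemma \ref{laplace} this function is not identically zero. Since $M^k$
is connected, its zero set has empty interior. By Corollary
\ref{supported}, every irreducible summand of $V$ has dimension at most
$N(k)$.

As $M$ spans $V$, the map that sends $v$ to the function
$g\mapsto\bil v{gx}$ embeds $V$ into $L^2(K)$. So an irreducible
representation $V_i$ occurs in $V$ at most $\dim V_i$ times. Hence
$\dim V\le m\,N(k)^2$.
\qed
\end{lab}

A compact connected semisimple group has only finitely many
representations of any given dimension, up to equivalence. So we get:

\begin{cor}\label{finite}
Let $K$ be compact, connected and semisimple. Only finitely many
irreducible representations of $K$ contain a vector $x\ne0$, not fixed by
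$K$, for which $\scrO_x$ is a spectrahedron or is rigidly convex.
\qed
\end{cor}

\begin{cor}\label{orbitdim}
For every $d$ there is a number $n(d)$ with the following property. If a
$d$-dimensional orbit of any compact connected Lie group, in an
irreducible representation, has a spectrahedron as its convex hull, then
this spectrahedron has dimension at most $n(d)$.
\end{cor}

\begin{proof}
We can assume that $d\ge1$ and that the representation is faithful. Then
the group acts faithfully and isometrically on the orbit, so its
dimension is at most $d(d+1)/2$. Every such group is a quotient of a
product of a torus and a simply connected compact group, taken from a
finite list. Apply Theorem \ref{main} to the groups in this list.
\end{proof}


\section{Coorbitopes and biorbitopes}

\begin{lab}
Let $\scrO_x\subset V$ be full-dimensional. Its \emph{coorbitope} is the
compact convex set
$$\scrO_x^o\>=\>\{y\in V\colon\bil yp\le1\text{ for all }p\in M\}.$$
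The extreme points of $\scrO_x^o$ form a $K$-invariant semialgebraic set.
For polar $V$, this set is a finite union of orbits \cite[Section~5]{ks}.
As in \cite{ks}, we call $\scrO_x$ a \emph{biorbitope} if the set is a
single orbit. In large representations the situation is very different.
\end{lab}

\begin{thm}\label{extreme}
Let $V$ be any representation of $K$, and let $\scrO_x\subset V$ be
full-dimensional. If $V$ has an irreducible summand of dimension $>N(k)$,
then the set of extreme points of $\scrO_x^o$ has dimension at least $k$.
\end{thm}

\begin{proof}
Let $E$ be the set of extreme points, and consider the semialgebraic set
$$I\>=\>\{(y,p_1,\dots,p_k)\in E\times M^k\colon
\bil y{p_1}=\dots=\bil y{p_k}=1\}.$$
For a supported tuple, the equations $\bil y{p_i}=1$ define a nonempty
compact face of $\scrO_x^o$, and this face contains an extreme point. So
$\dim I\ge kd$ by Corollary \ref{supported}. For fixed $y$, the analytic
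function $\bil y\cdot$ has mean zero on the connected manifold $M$. Hence
it takes the value $1$ on a set of dimension at most $d-1$. Therefore
$\dim I\le\dim E+k(d-1)$, and so $\dim E\ge k$.
\end{proof}

\begin{cor}\label{biorb}
Let $K$ be compact, connected and semisimple. Up to equivalence, only
finitely many representations of $K$, irreducible or not, contain a
full-dimensional orbitope whose coorbitope is the convex hull of finitely
many orbits. In particular, only finitely many contain a full-dimensional
biorbitope.
\end{cor}

\begin{proof}
The extreme points of such a coorbitope form a set of dimension $\le a$.
By Theorem \ref{extreme}, all irreducible summands of $V$ have dimension
at most $N(a+1)$, so they come from a finite list. Their multiplicities
are bounded as in the proof of Theorem \ref{main}.
\end{proof}


\section{Examples and remarks}

\begin{example}
Let $K=SO(3)$, and let $H_\ell$ be the space of spherical harmonics of
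degree $\ell$. The representations $H_1$ and $H_2$ are polar, so all
their orbitopes are spectrahedra \cite{ks}. By Corollary \ref{finite}
there is $\ell_0$ such that for $\ell\ge\ell_0$, no nonzero harmonic of
degree $\ell$ has a spectrahedral orbitope. This includes zonal and
sectoral harmonics and those with polyhedral symmetry, as well as generic
ones.
\end{example}

\begin{example}
The dependence on $m$ in Theorem \ref{main} cannot be dropped for general
$K$. The convex hull of the curve $\{(z,z^2,\dots,z^m)\colon|z|=1\}$ in
$\C^m$ is a spectrahedron, described by a Toeplitz matrix
\cite[Section~5]{sss}. It is an orbitope of the circle group with $m$
inequivalent summands. The same example shows that irreducibility is
needed in Corollary \ref{orbitdim}. Connectedness is needed there too, as
the regular simplices show.
\end{example}

\begin{rem}
Theorem \ref{faces} does not extend to a dense set of tuples. The
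supported tuples form a closed set, and by Lemma \ref{laplace} this set
is proper for irreducible $V$ and $k\ge3^d$. So in a large irreducible
representation, the simplices spanned by $k$ orbit points are faces for
one open set of tuples, and pass through the interior for another. It is
this transition that an algebraic interior cannot have.
\end{rem}

\begin{rem}\label{open}
We end with what is not proved here. First, the constants are not
effective. Apart from explicit values for the constants of Section~2,
which concern a fixed Lie algebra, the missing ingredient is a bound for
$C$ in Proposition \ref{uniform}. Second, we do not know whether the
bound on the number of summands can be removed from Theorem \ref{main}
when $K$ is semisimple, as it can in Corollary \ref{biorb}. It is used
only in Lemma \ref{laplace} and in the final dimension count. Third, the
results concern spectrahedra and not their linear projections, which need
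not be algebraic interiors.
\end{rem}


\begin{thebibliography}{99}

\bibitem{bln}
A.~Barvinok, S.\,J.~Lee, I.~Novik:
Neighborliness of the symmetric moment curve. arXiv:1104.5168.

\bibitem{bkm}
R.\,G.~Bettiol, M.~Kummer, R.\,A.\,E.~Mendes:
Two results on the convex algebraic geometry of sets with continuous
symmetries. arXiv:2408.03231.

\bibitem{bcr}
J.~Bochnak, M.~Coste, M.-F.~Roy:
\emph{Real Algebraic Geometry}. Springer, Berlin, 1998.

\bibitem{fe}
S.\,L.~Fernando:
Lie algebra modules with finite-dimensional weight spaces,~I.
Trans.\ Amer.\ Math.\ Soc.\ \textbf{322}, 757--781 (1990).

\bibitem{ga}
O.~Gabber:
The integrability of the characteristic variety.
Amer.\ J.\ Math.\ \textbf{103}, 445--468 (1981).

\bibitem{hv}
J.\,W.~Helton, V.~Vinnikov:
Linear matrix inequality representation of sets.
Comm.\ Pure Appl.\ Math.\ \textbf{60}, 654--674 (2007).

\bibitem{ka}
H.~Kaji:
On the tangentially degenerate curves.
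J.\ London Math.\ Soc.\ (2) \textbf{33}, 430--440 (1986).

\bibitem{ks}
T.~Kobert, C.~Scheiderer:
Spectrahedral representation of polar orbitopes. arXiv:2010.02045.

\bibitem{on}
A.\,L.~Onishchik:
\emph{Topology of Transitive Transformation Groups}.
Barth, Leipzig, 1994.

\bibitem{oai}
OpenAI:
A nonspectrahedral hyperbolicity cone.
Preprint, September 2026, github.com/openai/math.

\bibitem{ri}
R.\,W.~Richardson:
A rigidity theorem for subalgebras of Lie and associative algebras.
Illinois J.\ Math.\ \textbf{11}, 92--110 (1967).

\bibitem{ss}
R.~Sanyal, J.~Saunderson:
Spectral polyhedra. arXiv:2001.04361.

\bibitem{sss}
R.~Sanyal, F.~Sottile, B.~Sturmfels:
Orbitopes. Mathematika \textbf{57}, 275--314 (2011).

\bibitem{spw}
J.~Saunderson, P.\,A.~Parrilo, A.\,S.~Willsky:
Semidefinite descriptions of the convex hull of rotation matrices.
SIAM J.\ Optim.\ \textbf{25}, 1314--1343 (2015).

\bibitem{sch}
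C.~Scheiderer:
Spectrahedral shadows.
SIAM J.\ Appl.\ Algebra Geom.\ \textbf{2}, 26--44 (2018).

\bibitem{si}
R.~Sinn:
Algebraic boundaries of $SO(2)$-orbitopes.
Discrete Comput.\ Geom.\ \textbf{50}, 219--235 (2013).

\end{thebibliography}

\end{document}
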